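\documentclass[leqno]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{observation}[equation]{Observation}
\newtheorem{example}[equation]{Example}
\newtheorem{warning}[equation]{Warning}

\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\NK}{\mathit{NK}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\REnd}{\operatorname{REnd}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\D}{\operatorname{D}}
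\newcommand{\nn}{\mathfrak{n}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\triv}{\mathrm{triv}}

\title{\Large Polynomial homotopy invariance for the algebraic\\ $K$-theory of $\Cs$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for every real or complex $\Cs$-algebra $A$ and every $n\geq 0$, the map $K_n(A)\to K_n(A[t])$ of algebraic $K$-groups is an isomorphism. This settles the one-variable case of Rosenberg's conjecture that $\Cs$-algebras are $K_0$-regular, together with its analogue for all higher $K$-groups. With $r$ variables we obtain an isomorphism for $n\geq r-1$. The proof passes to a noncommutative Stone--\v{C}ech compactification, and then uses a d\'evissage theorem that requires no coherence hypothesis. The conjecture for arbitrarily many variables is not proved here; we show that it can be checked on stalks.
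\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

The subject of this paper is the algebraic $K$-theory of polynomial rings over a $\Cs$-algebra. A ring $R$ is \emph{$K_n$-regular} if the map $K_n(R)\to K_n(R[t_1,\dots,t_r])$ is bijective for every $r$, and \emph{$K$-regular} if this holds for all integers $n$. Regular noetherian rings are $K$-regular. A typical $\Cs$-algebra is not even coherent. Nevertheless, Rosenberg conjectured that every $\Cs$-algebra is $K_0$-regular \cite{Ros97,Ros05}. The first case of this conjecture is the case $n=0$ of the following.

\begin{question}\label{q:main}
Let $A$ be a $\Cs$-algebra and $n\geq 0$. Is $K_n(A)\to K_n(A[t])$ an isomorphism?
\end{question}

The answer is known to be positive for several classes of algebras, which are in fact $K$-regular. For stable algebras this comes from work of Higson, Suslin--Wodzicki, and Rosenberg \cite{Hig,SW,Ros97}, and for properly infinite algebras it is due to Corti\~nas--Phillips \cite{CP}. The commutative case is due to Rosenberg, Friedlander--Walker, and Corti\~nas--Thom over $\CC$ \cite{Ros97,FW,CT}, and to Aoki over $\RR$ \cite{Aoki1}. The arguments for the first two classes use infinitely many orthogonal copies of the algebra, and those for the third use algebraic geometry. Neither is available in general. We know of no earlier result on Question~\ref{q:main} for arbitrary $A$, even when $n=0$. For Banach algebras the answer is negative (Example~\ref{ex:banach}).

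\subsection{Homotopy invariance}

Our main result answers Question~\ref{q:main} affirmatively.

\begin{theorem}[Theorem~\ref{thm:main}]\label{intro:main}
Let $A$ be a real or complex $\Cs$-algebra and let $r\geq1$. Then
\[
K_n(A)\longrightarrow K_n(A[t_1,\dots,t_r])
\]
is an isomorphism for all $n\geq r-1$.
\end{theorem}

\begin{corollary}[Corollary~\ref{cor:consequences}]
Let $A$ be a unital $\Cs$-algebra. Then
\[
K_n(A[t,t^{-1}])\cong K_n(A)\oplus K_{n-1}(A)\qquad\text{for all } n\geq0 .
\]
Moreover, if $A$ is $K_0$-regular, then $A$ is $K$-regular.
\end{corollary}

\begin{warning}
Theorem~\ref{intro:main} does not prove all of Rosenberg's conjecture. It says nothing about $K_0$ in two or more variables, or about negative $K$-groups in one variable. It is also separate from Rosenberg's conjecture on \emph{continuous} homotopies, which is the subject of \cite{Aoki2}.
\end{warning}

\subsection{D\'evissage without coherence}

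For a regular coherent ring, homotopy invariance is proved by filtering a nilpotent endomorphism by its kernels or images. Over a $\Cs$-algebra these need not be finitely presented. We replace the image of an operator $x$ by the factorization $x=a\,|x|^{1/2}$. Only the annihilators of the two factors matter, and we call a ring \emph{tight} if all matrices over it have a factorization of this kind (Definition~\ref{def:tight}).

Call a dg category $\Lambda$ over a field $k$ \emph{positive} if its mapping complexes have no cohomology in negative degrees, and the identities form a basis for their cohomology in degree $0$.

\begin{theorem}[Theorem~\ref{thm:devissage}]\label{intro:devissage}
Let $R$ be a tight $k$-algebra and $\Lambda$ a positive dg category with set of objects $S$. Then for each $n\geq0$, the natural map
\[
\bigoplus_{S}K_n(R)\longrightarrow K_n(R\otimes\Lambda)
\]
is an isomorphism.
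\end{theorem}

For regular coherent $R$, statements of this type belong to the circle of Barwick's theorem of the heart; see \cite{Bar,BL,Efi}. The point of Theorem~\ref{intro:devissage} is that $\Perf(R)$ need not have a bounded t-structure.

\subsection{Covers and truncatedness}

Our strategy has a parallel in Haine's work on descent for compact Hausdorff spaces \cite{Haine}. Haine covers a space by a Stone--\v{C}ech compactification, where the desired statement holds because all covers split, and then descends along an infinite resolution by such spaces. Descent of this kind fails in general. It holds for truncated objects, because they only see a finite part of the resolution.

Our arguments resemble this method in three places, the last of which adapts the use of truncatedness in \cite{Haine}.
\begin{enumerate}
\item We place $A$ in the multiplier algebra $M$ of its stabilization, a noncommutative Stone--\v{C}ech compactification on which $K$-theory vanishes. This moves the problem up one degree, to a tight quotient of $M$.
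\item We cover a positive dg category by one whose $K$-theory splits into copies of $K(R)$. The kernel of the cover is again positive, so the process continues indefinitely. The group $K_n$ only sees $n$ steps of the resolution. What is left is a statement about $K_0$, which we prove after truncating a second infinite resolution.
\item By Theorem~\ref{intro:devissage}, the failure of homotopy invariance is measured by a \emph{truncated} spectrum, uniformly over a lattice of quotients of $A$. We deduce that its vanishing in the remaining degrees can be checked on stalks (Theorem~\ref{thm:stalks}).
\end{enumerate}

Several other ideas are borrowed. Interchanging the factors of $a\,|x|^{1/2}$ is the Aluthge transform \cite{Alu}, which Robert used to write nilpotent elements of $\Cs$-algebras as sums of commutators \cite{Rob}. Lemma~\ref{lem:aluthge} combines a version for several operators with the familiar shift equivalence between $ab$ and $ba$. Delooping a Banach ring by a nonclosed ideal of finite rank operators is due to Aoki \cite{Aoki2}, who uses $\ell^1$ where we use $\ell^2$. Presenting a category as a localization of a directed one is a standard device, and the idea of proving d\'evissage by shifting degrees along coconnective kernels comes from Efimov's work on the theorem of the heart \cite{Efi}.

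\subsection{Linear overview}

Section~\ref{sec:background} collects what we need about $K$-theory, dg categories, and $\Cs$-algebras. Section~\ref{sec:devissage} is purely algebraic and proves Theorem~\ref{intro:devissage}. In Section~\ref{sec:cstar} we deduce Theorem~\ref{intro:main} and its corollary. Section~\ref{sec:stalks} contains the reduction to stalks.

\section{Background}\label{sec:background}

In \S\ref{ss:K} we fix conventions for $K$-theory. In \S\ref{ss:positive} we recall how Koszul duality relates positive dg categories to finite-dimensional algebras. In \S\ref{ss:factor} we record the two facts from analysis that we use.

\subsection{Algebraic $K$-theory}\label{ss:K}

\begin{notation}
Throughout, $k$ is a field and $\otimes$ means $\otimes_k$. Complexes are graded cohomologically. Rings are unital and modules are right modules unless we say otherwise. For a small dg category $\Lambda$, we write $\D(\Lambda)$ for its derived category, $\Perf(\Lambda)$ for the compact objects, and $K(\Lambda)$ for the nonconnective $K$-theory spectrum of $\Perf(\Lambda)$. We write $\NK(R)$ for the cofiber of the split injection $K(R)\to K(R[t])$.
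\end{notation}

\begin{recollection}\label{rec:K}
The functor $K$ is invariant under quasi-equivalences, preserves filtered colimits, and is additive on triangles of exact functors and on semiorthogonal decompositions. A sequence $\mathcal A\to\mathcal B\to\mathcal C$ is \emph{exact} if $\mathcal A\to\mathcal B$ is fully faithful and $\mathcal C$ is the idempotent completion of $\mathcal B/\mathcal A$. Exact sequences go to fiber sequences in $K$-theory \cite{Kel,Sch}, and they remain exact after tensoring with a dg category over $k$ \cite{Dri}. A localization of compactly generated categories whose kernel is generated by compact objects of the source gives an exact sequence on compact objects \cite{Nee}.

In particular, let $e$ be an idempotent in a ring $M$ such that $Me\otimes^{\mathrm L}_{eMe}eM\to MeM$ is a quasi-isomorphism. Then
\[
\Perf(eMe)\to\Perf(M)\to\Perf(M/MeM)
\]
is exact.
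\end{recollection}

Write $k[\varepsilon]$ for the dg algebra with $\varepsilon$ in degree $1$, with $\varepsilon^2=0$, and with zero differential. The following is the usual identification of $\NK$-groups with Nil-groups.

\begin{lemma}\label{lem:P1}
For every dg $k$-algebra $B$ and integer $n$, there is an isomorphism
\[
\NK_n(B)\cong\coker\bigl(K_{n-1}(B)\to K_{n-1}(B\otimes k[\varepsilon])\bigr).
\]
\end{lemma}

\begin{proof}
The skyscraper sheaf $\mathcal O_\infty$ on $\mathbf P^1_k$ has derived endomorphism algebra $k[\varepsilon]$, so there is an exact sequence
\[
\Perf(k[\varepsilon])\to\Perf(\mathbf P^1_k)\to\Perf(k[t]).
\]
The full exceptional pair $(\mathcal O(-1),\mathcal O)$ gives an equivalence $K(B)^{\oplus2}\simeq K(B\otimes\Perf(\mathbf P^1_k))$. By the triangle $\mathcal O(-1)\to\mathcal O\to\mathcal O_\infty$, so does the pair $(\mathcal O_\infty,\mathcal O)$. We obtain a map of fiber sequences
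\[
\begin{array}{ccccc}
K(B)&\longrightarrow&K(B)\oplus K(B)&\longrightarrow&K(B)\\
\downarrow&&\downarrow&&\downarrow\\
K(B\otimes k[\varepsilon])&\longrightarrow&K(B\otimes\Perf(\mathbf P^1_k))&\longrightarrow&K(B[t]).
\end{array}
\]
The middle vertical map is an equivalence. The outer ones are induced by the units of the augmented algebras $k[\varepsilon]$ and $k[t]$, so they are split injective. Now take vertical cofibers.
\end{proof}

The next recollection is not needed for Theorems~\ref{intro:main} and~\ref{intro:devissage}.

\begin{recollection}\label{rec:regular}
Let $R$ be a ring.
\begin{enumerate}
\item If $R$ is $K_n$-regular, then $R$ is $K_{n-1}$-regular (Vorst; see \cite[\S V.8]{Wei}).
\item If $\NK_n(R)=0$ for all integers $n$, then $R$ is $K$-regular \cite{Dav}.
\end{enumerate}
\end{recollection}

\subsection{Positive dg categories}\label{ss:positive}

\begin{definition}
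A small dg category $\Lambda$ over $k$ is \emph{positive} if, for all objects $s$ and $s'$:
\begin{enumerate}
\item $\mathrm H^i\Lambda(s,s')=0$ for $i<0$;
\item $\mathrm H^0\Lambda(s,s')=0$ if $s\neq s'$, and the unit $k\to\mathrm H^0\Lambda(s,s)$ is bijective.
\end{enumerate}
\end{definition}

\begin{example}
The dg algebra $k[\varepsilon]$ is positive. A tensor product of positive dg algebras is positive.
\end{example}

\begin{observation}\label{obs:strict}
Let $\Lambda$ be positive. In each mapping complex, keep only the multiples of the identity in degrees $\leq0$, a linear complement to the coboundaries in degree $1$, and everything in degrees $\geq2$. This defines a dg subcategory whose inclusion is a quasi-equivalence. So we may always assume that $\Lambda$ is the direct sum of the span of the identities and a dg ideal $\bar\Lambda$ concentrated in degrees $\geq1$.

If the set of objects $S$ is finite, we then regard $\Lambda$ as an augmented dg algebra $k^S\oplus\bar\Lambda$ over the semisimple algebra $k^S$.
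\end{observation}

\begin{recollection}[Koszul duality]\label{rec:koszul}
Let $S$ be finite and $\Lambda=k^S\oplus\bar\Lambda$ as above. We use the bar and cobar constructions $\mathrm B$ and $\Omega$ of \cite[Chapter 2]{LV}, with tensor products taken over $k^S$. The counit $\Omega\mathrm B\Lambda\to\Lambda$ is a quasi-isomorphism.

The coalgebra $\mathrm B\Lambda$ is conilpotent and concentrated in degrees $\geq0$. It is the filtered union of its finite-dimensional dg subcoalgebras $C\supset k^S$. Indeed, the words of bounded length in a finite-dimensional graded subbimodule of $\bar\Lambda$ span a subcoalgebra $C_0$, and $C_0+dC_0$ is a dg subcoalgebra. Hence $\Omega\mathrm B\Lambda$ is the filtered union of the dg algebras $\Omega C$.

The linear dual of such a $C$ is a finite-dimensional dg algebra
\[
N=k^S\oplus\bar N,
\]
concentrated in degrees $\leq0$, in which $\bar N$ is a nilpotent dg ideal. As $\bar N[1]$ lies in degrees $\leq-1$, the complex $\mathrm BN$ is finite-dimensional in each degree, and its graded dual is $\Omega C$. The bar resolution therefore gives a quasi-isomorphism of dg algebras
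\[
\Omega C\simeq\REnd_N(k^S),
\]
compatible with the idempotents indexed by $S$. Here $k^S$ is a left $N$-module, and the order of multiplication in $N$ is chosen accordingly.
\end{recollection}

\subsection{Factorization in $\Cs$-algebras}\label{ss:factor}

In this subsection $B$ is a unital real or complex $\Cs$-algebra, and a bar denotes norm closure. Both lemmas are standard consequences of functional calculus.

\begin{lemma}\label{lem:root}
Let $x\in B$, and set $b=(x^*x)^{1/4}$ and $c=(xx^*)^{1/4}$. Then $b\in\overline{Bx}$ and $c\in\overline{xB}$, and there is an element $a\in\overline{xB}$ with $x=ab=ca$.
\end{lemma}

\begin{proof}
The elements $b$ and $c$ are limits of polynomials without constant term in $x^*x$ and $xx^*$, respectively. For $\delta>0$, put $a_\delta=x(b+\delta)^{-1}$. The $\Cs$-identity gives $\|xf(b)\|=\|b^2f(b)\|$ for continuous real-valued $f$. Hence
\[
\|a_\delta-a_{\delta'}\|\leq|\delta-\delta'|\qquad\text{and}\qquad\|a_\delta b-x\|\leq\delta\|b\| .
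\]
Let $a=\lim_{\delta\to0}a_\delta$. Since $cx=xb$, we have $ca_\delta=a_\delta b$, so $ca=ab=x$.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $\xi_1,\dots,\xi_m\in B$ and let $L$ be the closure of $\xi_1B+\dots+\xi_mB$. Then every $w\in L$ can be written as $\sum_iu_i^*v_i$ with $u_i,v_i\in\overline{\xi_i^*B}$.
\end{lemma}

\begin{proof}
Regard $\xi=(\xi_1,\dots,\xi_m)$ as a row, and let $|\xi|=(\xi^*\xi)^{1/2}\in\mathrm M_m(B)$. For a column $y\in B^m$, set $\theta(\xi y)=|\xi|y$. Since $(|\xi|y)^*(|\xi|y')=(\xi y)^*(\xi y')$, this is well defined and extends to an isometry $\theta\colon L\to B^m$ satisfying
\[
\theta(l)^*\theta(l')=l^*l' .
\]
As $|\xi|$ is a limit of polynomials in $\xi^*\xi$ without constant term, the $i$-th entry of $\theta(l)$ lies in $\overline{\xi_i^*B}$. By Lemma~\ref{lem:root}, $w=ca$ with $c=c^*$ and $a$ both in $\overline{wB}\subset L$. Thus $w=\theta(c)^*\theta(a)$.
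\end{proof}

\section{D\'evissage for tight rings}\label{sec:devissage}

We introduce tight rings in \S\ref{ss:tight} and show that they allow one to lower the order of a nilpotent action. This gives Theorem~\ref{intro:devissage} for $K_0$ in \S\ref{ss:K0}. In \S\ref{ss:covers} we descend along directed covers to reach the higher $K$-groups, and apply the result to polynomial rings.

\subsection{Tight rings}\label{ss:tight}

\begin{definition}\label{def:tight}
Let $R$ be a ring and $\mu\colon P'\to P$ a map of finitely generated projective $R$-modules. A factorization
\[
P'\xrightarrow{\ b\ }Q\xrightarrow{\ a\ }P
\]
of $\mu$ through a finitely generated projective module $Q$ is \emph{tight} if:
\begin{enumerate}
\item $\ker b=\ker\mu$;
\item every linear map $z\colon P\to R$ with $z\mu=0$ satisfies $za=0$.
\end{enumerate}
The ring $R$ is \emph{tight} if every such $\mu$ has a tight factorization.
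\end{definition}

\begin{observation}\label{obs:tight}
Condition (2) implies the same condition for maps $z$ from $P$ to any finitely generated projective module. A direct sum of tight factorizations is tight. A tight factorization of $\mu\oplus0$ gives one of $\mu$, by composing with the inclusion of $P'$ and the projection to $P$. So $R$ is tight as soon as every square matrix over $R$ has a tight factorization.
\end{observation}

\begin{example}
Let $X$ be an extremally disconnected compact Hausdorff space and $f\in\mathrm C(X)$. The closure $U$ of $\{f\neq0\}$ is clopen, and multiplication by $f$ factors tightly through the summand $\mathrm C(U)$. In a general tight ring the closure of an image does not split off, but $Q$ stands in for it as far as annihilators can tell.
\end{example}

\begin{notation}
Let $S$ be a finite set and $\Gamma=k^S\oplus\nn$ a finite-dimensional graded $k$-algebra, where $k^S$ is a subalgebra in degree $0$ and $\nn$ is a nilpotent graded ideal. Let $R$ be a $k$-algebra. We call a graded $(\Gamma,R)$-bimodule $P$ \emph{finite} if it is finitely generated and projective over $R$, and \emph{trivial} if $\nn P=0$. For a graded $(k^S,R)$-bimodule $P$, we write $P^{\triv}$ for $P$ with the zero action of $\nn$.
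\end{notation}

\begin{lemma}\label{lem:aluthge}
Assume that $R$ is tight. Let $P$ be a finite bimodule with $\nn^mP=0$, where $m\geq2$. Then there are exact sequences of finite bimodules
\[
0\to Q^{\triv}\to E\to P\to0\qquad\text{and}\qquad0\to\widetilde P\to E\to P^{\triv}\to0
\]
such that $\nn^{m-1}\widetilde P=0$.
\end{lemma}

\begin{proof}
The action map $\mu\colon\nn\otimes_{k^S}P\to P$ is a finite direct sum, indexed by degrees and elements of $S$, of maps between finitely generated projective $R$-modules. Factor each summand tightly. This gives a tight factorization $\mu=ab$ through a graded $(k^S,R)$-bimodule $Q$, where $a$ and $b$ are bimodule maps of degree $0$. As $\ker b=\ker\mu$, the map $b$ induces a map of graded $(k^S,R)$-bimodules
\[
\beta\colon\nn P\to Q
\]
such that $a\beta$ is the inclusion of $\nn P$ into $P$.

Let $E=P\oplus Q$ as a graded $(k^S,R)$-bimodule, and let $x\in\nn$ act by
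\[
x\cdot(p,q)=\bigl(xp,\beta(xp)\bigr).
\]
For $x,y\in\nn$ we have $x\cdot(y\cdot(p,q))=(xyp,\beta(xyp))=xy\cdot(p,q)$. Together with the $k^S$-linearity of $\beta$, this shows that $E$ is a finite $(\Gamma,R)$-bimodule. The first projection $E\to P$ is a surjective bimodule map with kernel $Q^{\triv}$.

The surjection $E\to P^{\triv}$ given by $(p,q)\mapsto p-aq$ is also a bimodule map, because $xp-a\beta(xp)=0$. Its kernel $\widetilde P=\{(aq,q)\mid q\in Q\}$ is finite. Let $z\in\nn^{m-1}$, regarded as an $R$-linear endomorphism of $P$. Then $z\mu=0$, so $za=0$ by tightness. Hence $z\cdot(aq,q)=(zaq,\beta(zaq))=0$.
\end{proof}

\subsection{D\'evissage in degree zero}\label{ss:K0}

\begin{notation}
Let $N=k^S\oplus\bar N$ be a finite-dimensional dg algebra as in Recollection~\ref{rec:koszul}, and let $R$ be a $k$-algebra. We write $\D(N,R)$ for the derived category of dg $(N,R)$-bimodules. For $s\in S$, we write $k_s$ for the corresponding summand of the $N$-module $k^S$.
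\end{notation}

\begin{lemma}\label{lem:strictify}
Let $X\in\D(N,R)$ be perfect as a complex of $R$-modules. Then $X$ is isomorphic to a dg bimodule whose underlying graded $R$-module is finitely generated and projective.
\end{lemma}

\begin{proof}
Let $Z$ be a dg bimodule that is perfect over $R$ and has no cohomology in degrees $>j$. Then $\mathrm H^j(Z)$ is finitely generated over $R$, so there is a map $(N\otimes R)^{\oplus l}[-j]\to Z$ that is surjective on $\mathrm H^j$. Since $N$ is finite-dimensional and lies in degrees $\leq0$, the cone is perfect over $R$ and has no cohomology in degrees $\geq j$. Starting from $X$ and iterating, we obtain a semifree resolution $Y\to X$ that is bounded above and has finitely many generators in each degree. In particular, each $Y^i$ is a finitely generated free $R$-module.

As a complex of $R$-modules, $Y$ is homotopy equivalent to a complex of projectives concentrated in degrees $\geq c$, for some $c$. So $\cdots\to Y^{c-1}\to Y^c$ is a free resolution of $W=Y^c/dY^{c-1}$, and
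\[
\operatorname{Tor}^R_1(W,L)=\mathrm H^{c-1}(Y\otimes_RL)=0
\]
for every left $R$-module $L$. Thus $W$ is finitely presented and flat, hence projective.

The subcomplex $Y'=Y^{<c}\oplus dY^{c-1}$ is acyclic. It is stable under $N$, because elements of $N$ do not raise degrees and those of degree $0$ are cocycles. The quotient $Y/Y'$ has terms $W,Y^{c+1},Y^{c+2},\dots$, and is the required model.
\end{proof}

\begin{lemma}\label{lem:generate}
Assume that $R$ is tight. Let $\mathcal T\subset\D(N,R)$ be the smallest strictly full triangulated subcategory containing $k_s\otimes P$ for all $s\in S$ and all finitely generated projective $R$-modules $P$. Then $\mathcal T$ contains every object that is perfect over $R$.
\end{lemma}

Note that no retracts are allowed in the definition of $\mathcal T$.

\begin{proof}
Let $\Gamma=N\oplus N\partial$ be the graded algebra obtained from $N$ by adjoining an element $\partial$ of degree $1$ with
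\[
\partial^2=0\qquad\text{and}\qquad\partial x-(-1)^{|x|}x\partial=dx\quad(x\in N).
\]
A dg $(N,R)$-bimodule is the same thing as a graded $(\Gamma,R)$-bimodule. The ideal $\bar N\oplus\bar N\partial$ is nilpotent, since its $m$-th power lies in $\bar N^m\oplus\bar N^m\partial$, and the quotient of $\Gamma$ by it is $k^S[\partial]/(\partial^2)$. So $\nn=\bar N\oplus N\partial$ is a nilpotent ideal, and $\Gamma=k^S\oplus\nn$.

By Lemma~\ref{lem:strictify}, it is enough to show that every finite $(\Gamma,R)$-bimodule $P$ lies in $\mathcal T$. We use induction on an integer $m$ with $\nn^mP=0$. If $m=1$, then $P$ has zero differential and is a finite sum of shifts of generators of $\mathcal T$. If $m\geq2$, the two exact sequences of Lemma~\ref{lem:aluthge} give exact triangles in $\D(N,R)$. The second shows that $E\in\mathcal T$, and then the first shows that $P\in\mathcal T$.
\end{proof}

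\begin{notation}
Let $R$ be a $k$-algebra and $\Lambda$ a small dg category with set of objects $S$. Each object defines a dg functor $R\to R\otimes\Lambda$. We write
\[
\alpha_n^\Lambda\colon\bigoplus_SK_n(R)\to K_n(R\otimes\Lambda)
\]
for the sum of the induced maps.
\end{notation}

\begin{proposition}\label{prop:K0}
If $R$ is tight and $\Lambda$ is positive, then $\alpha_0^\Lambda$ is surjective.
\end{proposition}

\begin{proof}
Since $K_0$ preserves filtered colimits, we may assume that $S$ is finite. By Observation~\ref{obs:strict} and Recollection~\ref{rec:koszul}, we may further assume that $\Lambda=\REnd_N(k^S)$. Consider the map of dg algebras
\[
R\otimes\REnd_N(k^S)\to\REnd_{\D(N,R)}(k^S\otimes R).
\]
Computed with the bar resolution, it is the map $R\otimes\Hom_k(\mathrm BN,k)\to\Hom_k(\mathrm BN,R)$. This is an isomorphism because $\mathrm BN$ is finite-dimensional in each degree.

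Hence $\Perf(R\otimes\Lambda)$ is equivalent to the thick subcategory of $\D(N,R)$ generated by $k^S\otimes R$, and the $s$-th component of $\alpha^\Lambda_0$ becomes $[P]\mapsto[k_s\otimes P]$. This thick subcategory contains $\mathcal T$ and consists of objects that are perfect over $R$. By Lemma~\ref{lem:generate} it equals $\mathcal T$. Its Grothendieck group is therefore generated by the classes $[k_s\otimes P]$.
\end{proof}

\subsection{Descent along directed covers}\label{ss:covers}

\begin{definition}
Let $\Lambda$ be a positive dg category with set of objects $S$. Its \emph{directed cover} is the dg category $\Delta$ with set of objects $S\times\NN$ and mapping complexes
\[
\Delta\bigl((s,i),(s',j)\bigr)=
\begin{cases}
\Lambda(s,s')&\text{if }i<j,\\
k\cdot\mathrm{id}_s&\text{if }(s,i)=(s',j),\\
0&\text{otherwise.}
\end{cases}
\]
Composition is inherited from $\Lambda$, and $(s,i)\mapsto s$ defines a dg functor $\pi\colon\Delta\to\Lambda$.

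Write $h_{s,i}$ for the module represented by $(s,i)$, and $C_{s,i}$ for the cone of the map $h_{s,i}\to h_{s,i+1}$ given by $\mathrm{id}_s$. Let $\Lambda'$ be the full dg subcategory of $\Delta$-modules on the objects $C_{s,i}$.
\end{definition}

\begin{lemma}\label{lem:kernel}
The dg category $\Lambda'$ is positive.
\end{lemma}

\begin{proof}
The value of $C_{s,i}$ at an object $(s',j)$ is the cone of
\[
\Delta\bigl((s',j),(s,i)\bigr)\to\Delta\bigl((s',j),(s,i+1)\bigr).
\]
This cone is acyclic if $j<i$ or $j>i+1$. If $j=i$, it is $\Lambda(s',s)$ when $s'\neq s$, and the cone of $k\to\Lambda(s,s)$ when $s'=s$. In both cases its cohomology lies in degrees $\geq1$. If $j=i+1$, it is $k$ when $s'=s$ and zero otherwise. Thus the values of $C_{s,i}$ have no cohomology in negative degrees, and their only cohomology in degree $0$ is one copy of $k$ at $(s,i+1)$.

By the Yoneda lemma, there is a fiber sequence
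\[
\Lambda'(C_{s',j},C_{s,i})\to C_{s,i}(s',j+1)\to C_{s,i}(s',j).
\]
So the left-hand term has no cohomology in negative degrees, and its $\mathrm H^0$ is the kernel of the right-hand map on $\mathrm H^0$. This kernel is $k$ if $(s',j)=(s,i)$, and zero otherwise. In the first case it is spanned by the identity, since $C_{s,i}$ is not acyclic.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $R$ be any $k$-algebra. Then:
\begin{enumerate}
\item The sequence $\Perf(R\otimes\Lambda')\to\Perf(R\otimes\Delta)\to\Perf(R\otimes\Lambda)$ is exact.
\item For every $n$, the map $\alpha^\Delta_n$ is an isomorphism.
\item For every $n$, the composite of $\alpha_n^{\Lambda'}$ with $K_n(R\otimes\Lambda')\to K_n(R\otimes\Delta)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), consider the induction functor $\pi_!\colon\D(R\otimes\Delta)\to\D(R\otimes\Lambda)$ and its right adjoint $\pi^*$. Both preserve colimits. Write $h_s$ for the $\Lambda$-module represented by $s$. By the definition of $\Delta$,
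\[
\pi^*(R\otimes h_s)=\operatorname*{colim}_jR\otimes h_{s,j}.
\]
Hence the counit $\pi_!\pi^*\to\mathrm{id}$ is an equivalence on generators, and so is an equivalence. It follows that $\pi_!$ is a localization, whose kernel is generated by the cones of the unit maps $R\otimes h_{s,i}\to\pi^*(R\otimes h_s)$. Each of these cones is a colimit of iterated extensions of the objects $R\otimes C_{s,j}$ with $j\geq i$. These objects are compact and are killed by $\pi_!$, so they generate the kernel. Their mapping complexes are those of $R\otimes\Lambda'$. Now apply Recollection~\ref{rec:K}.

For (2), note that the objects of a finite full subcategory of $\Delta$, listed so that the second coordinate is nondecreasing, form an exceptional collection. The claim follows from additivity and passage to the filtered colimit.

For (3), use (2) to regard the composite as an endomorphism of $\bigoplus_{S\times\NN}K_n(R)$. By additivity, it sends a class $y$ in position $(s,i)$ to $y$ in position $(s,i+1)$ minus $y$ in position $(s,i)$. This map is injective, as one sees by considering the largest $i$ that occurs in a nonzero element.
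\end{proof}

\begin{theorem}\label{thm:devissage}
Let $R$ be a tight $k$-algebra and $\Lambda$ a positive dg category. Then $\alpha_n^\Lambda$ is an isomorphism for every $n\geq0$.
\end{theorem}

\begin{proof}
The augmentation $\Lambda\to\Lambda/\bar\Lambda$ provided by Observation~\ref{obs:strict} shows that $\alpha_n^\Lambda$ is split injective. We prove surjectivity by induction on $n$, for all positive $\Lambda$ at once. The case $n=0$ is Proposition~\ref{prop:K0}.

Let $n\geq1$. Lemma~\ref{lem:cover}(1) gives an exact sequence
\[
K_n(R\otimes\Delta)\to K_n(R\otimes\Lambda)\to K_{n-1}(R\otimes\Lambda')\to K_{n-1}(R\otimes\Delta).
\]
By Lemma~\ref{lem:kernel} and the inductive hypothesis, $\alpha^{\Lambda'}_{n-1}$ is surjective. Lemma~\ref{lem:cover}(3) then shows that the last map is injective. So the first map is surjective. By Lemma~\ref{lem:cover}(2), its image is the image of $\alpha_n^\Lambda$.
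\end{proof}

\begin{corollary}\label{cor:tightpoly}
Let $R$ be a tight $k$-algebra and $r\geq0$. Then $K_n(R)\to K_n(R[t_1,\dots,t_r])$ is an isomorphism for all $n\geq r$.
\end{corollary}

\begin{proof}
We show by induction on $r$ that for every positive dg algebra $\Lambda$, the map
\[
K_n(R)\to K_n\bigl(R\otimes\Lambda\otimes k[t_1,\dots,t_r]\bigr)
\]
is an isomorphism for $n\geq r$. The corollary is the case $\Lambda=k$. For $r=0$, this is Theorem~\ref{thm:devissage}.

Let $n\geq r\geq1$, and put $B=R\otimes\Lambda\otimes k[t_1,\dots,t_{r-1}]$. The inductive hypothesis applies to both $\Lambda$ and $\Lambda\otimes k[\varepsilon]$ in degree $n-1$. So $K_{n-1}(B)\to K_{n-1}(B\otimes k[\varepsilon])$ is an isomorphism, and $\NK_n(B)=0$ by Lemma~\ref{lem:P1}. Therefore $K_n(R)\cong K_n(B)\cong K_n(B[t])$.
\end{proof}

\section{Homotopy invariance for $\Cs$-algebras}\label{sec:cstar}

From now on $k$ is $\RR$ or $\CC$. In \S\ref{ss:locallyclosed} we show that $\Cs$-algebras are tight, as are their quotients by certain nonclosed ideals. In \S\ref{ss:stonecech} we use one such quotient to gain a degree, which proves the main theorem. In \S\ref{ss:necessity} we show that the theorem does not extend to Banach algebras.

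\subsection{Locally closed ideals}\label{ss:locallyclosed}

\begin{definition}
A two-sided ideal $I$ in a unital $\Cs$-algebra $B$ is \emph{locally closed} if $\overline{yB}\subset I$ for every $y\in I$.
\end{definition}

\begin{observation}\label{obs:matrices}
Recall that if $yy^*\leq h$, then $y=\lim_{\delta\to0}h(h+\delta)^{-1}y$ lies in $\overline{hB}$. Let $I$ be locally closed. For $y\in I$, we have $y^*\in\overline{y^*yB}\subset I$. So $I$ is self-adjoint, and $\overline{By}\subset I$ as well.

The ideal $\mathrm M_m(I)\subset\mathrm M_m(B)$ is also locally closed. Indeed, given $y\in\mathrm M_m(I)$, let $h=\sum_{i,j}y_{ij}y_{ij}^*\in I$. Then all entries of all elements of $\overline{y\,\mathrm M_m(B)}$ lie in $\overline{hB}\subset I$.
\end{observation}

\begin{proposition}\label{prop:tight}
Let $I$ be a locally closed ideal in a unital $\Cs$-algebra $B$. Then $B/I$ is tight.
\end{proposition}

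\begin{proof}
By Observation~\ref{obs:tight}, it suffices to factor square matrices. Write $B'=\mathrm M_m(B)$ and $I'=\mathrm M_m(I)$. Given $x\in B'$, Lemma~\ref{lem:root} provides a factorization $x=ab$ with $a\in\overline{xB'}$ and $b\in\overline{B'x}$. Let $y,z\in B'$. By Observation~\ref{obs:matrices},
\[
xy\in I'\ \Longrightarrow\ by\in\overline{B'xy}\subset I'
\qquad\text{and}\qquad
zx\in I'\ \Longrightarrow\ za\in\overline{zxB'}\subset I' .
\]
Taking for $y$ a matrix with one nonzero column, and for $z$ a matrix with one nonzero row, gives the two conditions of Definition~\ref{def:tight} over $B/I$.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $e$ be a projection in a unital $\Cs$-algebra $M$. Write $A=eMe$, and let $F=MeM$ be the ideal generated algebraically by $e$. Then:
\begin{enumerate}
\item The ideal $F$ is locally closed.
\item The $A$-module $Me$ is flat, and the multiplication map $Me\otimes_AeM\to F$ is bijective.
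\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $y\in F$ as $\sum_i\xi_i\eta_i$ with $\xi_i\in Me$. By Lemma~\ref{lem:sum}, every element of $\overline{yM}$ has the form $\sum_iu_i^*v_i$ with $v_i\in\overline{\xi_i^*M}\subset eM$. So it lies in $F$.

For (2), let $\xi=(\xi_1,\dots,\xi_m)$ be a row with entries in $Me$. Apply Lemma~\ref{lem:root} to the square matrix whose first row is $\xi$ and whose other rows are zero. We get $\xi=\zeta b$, where $b=(\xi^*\xi)^{1/4}\in\mathrm M_m(A)$ and $\zeta$ is a row. Multiplying the entries of $\zeta$ on the right by $e$, we may assume that they lie in $Me$. Since $b$ is a limit of polynomials in $\xi^*\xi$ without constant term, every column $\eta\in M^m$ with $\xi\eta=0$ satisfies $b\eta=0$.

For $\eta\in A^m$, this is the equational criterion for the flatness of $Me$. For $\eta\in(eM)^m$, it shows that $\sum_i\xi_i\eta_i=0$ implies
\[
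\sum_i\xi_i\otimes\eta_i=\sum_j\zeta_j\otimes(b\eta)_j=0 .
\]
So the multiplication map is injective. It is surjective by the definition of $F$.
\end{proof}

\subsection{Passing to the Stone--\v{C}ech compactification}\label{ss:stonecech}

\begin{notation}
Let $A$ be a unital $\Cs$-algebra. We write $M$ for the $\Cs$-algebra of adjointable operators on the Hilbert module $H=\ell^2(\NN;A)$. Equivalently, $M$ is the multiplier algebra of the stabilization of $A$. Let $e\in M$ be the projection onto the first coordinate, so that $eMe=A$. The ideal $F=MeM$ consists of the operators of finite rank.
\end{notation}

\begin{proposition}\label{prop:deloop}
For all $r\geq0$ and all integers $n$, there are isomorphisms
\[
K_{n+1}\bigl((M/F)[t_1,\dots,t_r]\bigr)\cong K_n\bigl(A[t_1,\dots,t_r]\bigr),
\]
compatible with the inclusions of the constant polynomials.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:corner}(2) and Recollection~\ref{rec:K}, the sequence
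\[
\Perf(A)\to\Perf(M)\to\Perf(M/F)
\]
is exact, and it stays exact after tensoring with $k[t_1,\dots,t_r]$. So it suffices to show that $K(M[t_1,\dots,t_r])=0$. This is the Eilenberg swindle. A unitary $H\cong\bigoplus_\NN H$ defines a unital endomorphism $\varphi(x)=\bigoplus_\NN x$ of $M$, and $\varphi$ is unitarily equivalent to $\mathrm{id}\oplus\varphi$. Extension of scalars along $\varphi$ is therefore an exact endofunctor $\Phi$ of $\Perf(M[t_1,\dots,t_r])$ with $\Phi\simeq\mathrm{id}\oplus\Phi$. By additivity, the identity map of $K(M[t_1,\dots,t_r])$ is zero.
\end{proof}

For a nonunital $\Cs$-algebra $A$ with unitization $A^+$, we understand $K_n(A[t_1,\dots,t_r])$ to be the kernel of the split surjection $K_n(A^+[t_1,\dots,t_r])\to K_n(k[t_1,\dots,t_r])$. By excision \cite{SW}, this agrees with the other usual definitions.

\begin{theorem}\label{thm:main}
Let $A$ be a real or complex $\Cs$-algebra and let $r\geq1$. Then the map $K_n(A)\to K_n(A[t_1,\dots,t_r])$ is an isomorphism for all $n\geq r-1$.
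\end{theorem}

\begin{proof}
The map for $A$ is a retract of the map for $A^+$, so we may assume that $A$ is unital. By Lemma~\ref{lem:corner}(1) and Proposition~\ref{prop:tight}, the $k$-algebra $M/F$ is tight. Since $n+1\geq r$, Corollary~\ref{cor:tightpoly} shows that
\[
K_{n+1}(M/F)\to K_{n+1}\bigl((M/F)[t_1,\dots,t_r]\bigr)
\]
is an isomorphism. Now apply Proposition~\ref{prop:deloop}.
\end{proof}

\begin{corollary}\label{cor:consequences}
Let $A$ be a unital $\Cs$-algebra. Then:
\begin{enumerate}
\item For each $n\geq0$, we have $K_n(A[t,t^{-1}])\cong K_n(A)\oplus K_{n-1}(A)$.
\item The following are equivalent: $A$ is $K$-regular; $A$ is $K_0$-regular; $\NK_n(A)=0$ for all $n<0$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, $\NK_n(A)=0$ for $n\geq0$. Item (1) follows from the fundamental theorem \cite[\S V.8]{Wei}, which gives
\[
K_n(A[t,t^{-1}])\cong K_n(A)\oplus K_{n-1}(A)\oplus\NK_n(A)^{\oplus2}.
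\]
In (2), the first condition implies the second by definition. The second implies the third by Recollection~\ref{rec:regular}(1). The third implies that all groups $\NK_n(A)$ vanish, and hence implies the first by Recollection~\ref{rec:regular}(2).
\end{proof}

\subsection{The necessity of the $\Cs$-condition}\label{ss:necessity}

\begin{example}\label{ex:banach}
Let $A$ be the Banach algebra $\CC[x]/(x^2)$. The unit $1+xt$ defines a nonzero class in $\NK_1(A)$, detected by the determinant.

Next, let $A$ be the algebra of functions $f$ in the disk algebra with $f'(0)=0$. This is a closed subalgebra of a commutative $\Cs$-algebra. It is a domain containing $z^2$ and $z^3$ but not $z$, so it is not seminormal. Hence $\operatorname{Pic}(A)\to\operatorname{Pic}(A[t])$ is not surjective \cite[\S I.3]{Wei}, and $\NK_0(A)\neq0$.
\end{example}

\begin{warning}
It is essential that we do not take the closure of $F$. The closure is the stabilization of $A$, whose algebraic $K$-theory is topological $K$-theory \cite{SW}. The price is that $M/F$ is not a $\Cs$-algebra, so Proposition~\ref{prop:deloop} cannot be applied a second time. This is why our argument stops at $n=r-1$.
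\end{warning}

\section{Descent in the remaining degrees}\label{sec:stalks}

Let $A$ be a unital complex $\Cs$-algebra. By Corollary~\ref{cor:consequences}, what remains of Rosenberg's conjecture for $A$ is the vanishing of the spectrum $\NK(A)$. We think of the quotients of $A$ by locally closed ideals as the closed subsets of a space. In \S\ref{ss:MV} we check that $\NK$ satisfies descent for finite closed covers of this space. That alone would not imply that $\NK$ is detected on stalks, for the same reason that sheaves need not be hypercomplete (see \cite[\S1]{Haine}). In \S\ref{ss:points} we use truncatedness to remove this difficulty.

\subsection{Descent for closed covers}\label{ss:MV}

\begin{recollection}[excision]\label{rec:excision}
Suslin and Wodzicki \cite{SW} show that an extension of rings whose kernel is an H-unital $\mathbf Q$-algebra induces a fiber sequence in $K$-theory, and that $\Cs$-algebras are H-unital. H-unitality is preserved by filtered colimits and by adjoining a polynomial variable.

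A locally closed ideal $I\subset A$ is the filtered union of the $\Cs$-algebras $\overline{hAh}$, where $h$ ranges over the positive elements of $I$. So every extension of rings with kernel $I$ induces a fiber sequence on $\NK$.
\end{recollection}

\begin{lemma}\label{lem:MV}
Let $I$ and $J$ be locally closed ideals of $A$. Then $I\cap J$ and $I+J$ are locally closed, and there is a fiber sequence
\[
\NK\bigl(A/(I\cap J)\bigr)\to\NK(A/I)\oplus\NK(A/J)\to\NK\bigl(A/(I+J)\bigr).
\]
\end{lemma}

\begin{proof}
The claim about $I\cap J$ is clear. Let $\xi_1\in I$ and $\xi_2\in J$. By Lemma~\ref{lem:sum}, every element of $\overline{(\xi_1+\xi_2)A}$ has the form $u_1^*v_1+u_2^*v_2$ with $v_1\in\overline{\xi_1^*A}\subset I$ and $v_2\in\overline{\xi_2^*A}\subset J$. So $I+J$ is locally closed.

Since $I/(I\cap J)\cong(I+J)/J$, Recollection~\ref{rec:excision} shows that $\NK$ carries the square formed by $I\cap J$, $I$, $J$, and $I+J$ to a cartesian square. Map this square to the constant square at $\NK(A)$, take cofibers, and apply Recollection~\ref{rec:excision} again.
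\end{proof}

\subsection{Reduction to stalks}\label{ss:points}

\begin{definition}
A proper locally closed ideal $P\subset A$ is \emph{irreducible} if it is not the intersection of two strictly larger locally closed ideals. In this case we call $A/P$ a \emph{stalk} of $A$.
\end{definition}

\begin{theorem}\label{thm:stalks}
If every stalk of $A$ is $K$-regular, then $A$ is $K$-regular.
\end{theorem}

\begin{proof}
By Recollection~\ref{rec:regular}(2), it suffices to show that $\NK(A/I)=0$ for every locally closed ideal $I$. Suppose not. By Proposition~\ref{prop:tight} and Corollary~\ref{cor:tightpoly}, we have $\NK_n(A/I)=0$ for all $I$ and all $n\geq1$. So there is a largest $n$ such that $\NK_n(A/I)\neq0$ for some $I$. Choose such an $I$ and a nonzero class $y\in\NK_n(A/I)$.

A union of a chain of locally closed ideals is locally closed, and $\NK_n$ preserves filtered colimits. By Zorn's lemma, there is a locally closed ideal $P\supset I$ that is maximal subject to $y$ having nonzero image in $\NK_n(A/P)$. Suppose that $P=P_1\cap P_2$ for strictly larger locally closed ideals $P_1$ and $P_2$. By maximality, $y$ vanishes over $A/P_1$ and over $A/P_2$. By Lemma~\ref{lem:MV}, its image in $\NK_n(A/P)$ then comes from $\NK_{n+1}(A/(P_1+P_2))$, which is zero by the choice of $n$. This is impossible, so $P$ is irreducible. But then $A/P$ is a stalk that is not $K$-regular.
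\end{proof}

\begin{corollary}
Every complex $\Cs$-algebra is $K_0$-regular if and only if every stalk of every unital complex $\Cs$-algebra is $K$-regular.
\end{corollary}

\begin{proof}
One direction follows from Theorem~\ref{thm:stalks} by unitization. Conversely, suppose that all complex $\Cs$-algebras are $K_0$-regular. By Corollary~\ref{cor:consequences}, $\NK$ vanishes on all of them. By Recollection~\ref{rec:excision}, it then vanishes on all locally closed ideals and on the corresponding quotients. Conclude by Recollection~\ref{rec:regular}(2).
\end{proof}

\end{document}
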